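\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[left=2.5cm,right=2.5cm,top=3.5cm,bottom=3.5cm]{geometry}
\usepackage{amsmath,amssymb,mathtools,mathrsfs,enumerate}
\numberwithin{equation}{section}
\usepackage{hyperref}
\usepackage[noabbrev,capitalize]{cleveref}
\usepackage[initials]{amsrefs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\weakto}{\rightharpoonup}
\newcommand{\Haus}[1]{\mathscr{H}^{#1}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\F}{\mathbf{F}}
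\newcommand{\E}{\mathbf{E}}
\newcommand{\Ch}{\mathscr{F}}
\newcommand{\Cy}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\res}{\mathbin{\llcorner}}
\renewcommand{\phi}{\varphi}
\renewcommand{\rho}{\varrho}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diverg}{div}
\DeclarePairedDelimiter{\set}{\{}{\}}
\allowdisplaybreaks

\begin{document}

\title[Fractional mass in higher codimension]{A distributional approach to fractional mass in higher codimension: existence, regularity and asymptotics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Fractional variation, fractional mass, integral flat chain, Plateau problem, non-local minimal surface, excess decay, Gamma-convergence.}
\subjclass[2020]{49Q15, 49Q05, 26A33, 35R11}

\begin{abstract}
The fractional Caccioppoli $\alpha$-perimeter of a set is the total variation of the Riesz potential of order $1-\alpha$ of its oriented boundary. We use the same formula to define the fractional $\alpha$-mass of a $k$-dimensional integral flat chain in~$\R^n$, and we study its minimizers in every codimension $n-k\ge2$. We prove an isoperimetric inequality, a compactness theorem and the existence of solutions to the Plateau problem. Our main result is that, for every $\alpha\in(0,1)$, a minimizer close to a plane of multiplicity one is a $C^{1,\gamma}$ graph, with estimates which are uniform as $\alpha\to1^-$. Finally, the fractional mass $\Gamma$-converges to the mass as $\alpha\to1^-$, and the solutions to the Plateau problem converge to an area-minimizing current, in $C^{1,\gamma}$ near its regular points of multiplicity one.
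\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{From fractional variation to fractional mass}

Let $\alpha\in(0,1)$. Comi and Stefani~\cite{CS19} defined the \emph{fractional Caccioppoli $\alpha$-perimeter} of a set $E\subset\R^n$ as the total variation of the fractional gradient $D^\alpha\chi_E$. In~\cite{CS23} they proved that it $\Gamma$-converges to De Giorgi's perimeter as $\alpha\to1^-$. One of their tools is the formula
\begin{equation}\label{eq:CS}
D^\alpha\chi_E=I_{1-\alpha}D\chi_E
\qquad\text{for }\chi_E\in BV(\R^n),
\end{equation}
where $I_{1-\alpha}$ is the Riesz potential, see~\cite{CS23}*{Proposition~3.2}. The right-hand side of~\eqref{eq:CS} involves only the oriented boundary of~$E$, so it makes sense for oriented surfaces of any dimension. We show that this leads to a theory of non-local minimal surfaces in higher codimension.

Throughout the paper, $k\ge1$ and $d:=n-k\ge2$. We regard $k$-currents as distributions with values in the space $\Lambda_k\R^n$ of $k$-vectors, which we endow with the Euclidean norm. An \emph{integral flat chain} is a current $F+\de S$, where $F$ and $S$ are integer rectifiable with compact support. We set
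\begin{equation*}
a_T:=I_{1-\alpha}T,
\qquad
\M^\alpha(T):=|a_T|(\R^n),
\end{equation*}
and we call $\M^\alpha(T)$ the \emph{fractional $\alpha$-mass} of~$T$. We also let $\M^1:=\M$ be the usual mass. We denote by $\Ch^\alpha_k$ the group of integral flat $k$-chains $T$ such that $a_T$ is a Radon measure on~$\R^n$. It contains all integer rectifiable currents with compact support. If $Z\in\Ch_k^\alpha$ is a \emph{cycle}, that is, $\de Z=0$, then $\M^\alpha(Z)<+\infty$.

We say that $T\in\Ch^\alpha_k$ is an \emph{$\alpha$-minimizer} in an open set $\Omega$ if $\de T=0$ in~$\Omega$ and
\begin{equation}\label{eq:min}
\big(|a_{T+Z}|-|a_T|\big)(\R^n)\ge0
\end{equation}
for every cycle $Z\in\Ch^\alpha_k$ with $\supp Z\subset\Omega$. The signed measure in~\eqref{eq:min} is dominated by~$|a_Z|$, so it is finite even when $\M^\alpha(T)=+\infty$.

\subsection{Non-local minimal surfaces in the literature}

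In codimension one, the regularity theory for minimizers of the standard fractional perimeter is due to Caffarelli, Roquejoffre and Savin~\cite{CRS10}. The $\Gamma$-convergence of that functional was proved in~\cite{ADPM11}, and regularity estimates which are uniform as $\alpha\to1^-$ were obtained in~\cite{CV13}. The improvement of flatness in~\cites{CRS10,CV13} rests on the maximum principle. A recent variational proof~\cite{WW26}, valid for stationary sets, rests on a monotonicity formula.

In higher codimension a surface no longer separates two phases, and several replacements for the fractional perimeter have been proposed. Caselli, Freguglia and Picenni~\cites{CFP24,CFP26} work in codimension two through fractional energies of circle-valued maps. They prove $\Gamma$-convergence to the area and study the singularities of these maps. A fractional mass for $1$-currents is introduced in~\cite{CHKOP}. Mihaila and Seguin~\cite{MS23} define a fractional $k$-dimensional measure, and list existence, regularity and the isoperimetric inequality as open problems. See also~\cite{Z19} for a compactness theory of fractal currents. Our functional is different from all of these. To our knowledge, no regularity theorem for the minimizing surfaces was previously available for a fractional area in codimension higher than one.

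\subsection{Compactness and \texorpdfstring{$\Gamma$}{Gamma}-convergence}

Our first result is the fractional counterpart of the theorems of Federer and Fleming~\cite{FF60}. It also carries the $\Gamma$-convergence theorem of~\cite{CS23} over to higher codimension.

\begin{theorem}[Isoperimetric inequality, compactness and $\Gamma$-limit]\label{res:FF}
Let $\alpha_0\in(0,1)$.
\begin{enumerate}[(i)]
\item If $\alpha\in[\alpha_0,1)$, then every cycle $Z\in\Ch_k^\alpha$ is the boundary of an integer rectifiable current~$S$ with
\begin{equation*}
\M(S)\le C_{n,\alpha_0}\,\M^\alpha(Z)^{\frac{k+1}{k+1-\alpha}}.
\end{equation*}
\item Let $\alpha_i\in[\alpha_0,1)$ converge to $\alpha\in[\alpha_0,1]$. Let $Z_i\in\Ch_k^{\alpha_i}$ be cycles supported in a fixed ball, with $\sup_i\M^{\alpha_i}(Z_i)<+\infty$. Then a subsequence converges in the integral flat distance to an integral flat cycle~$Z$, and $\M^\alpha(Z)\le\liminf_i\M^{\alpha_i}(Z_i)$ along it. If $\alpha=1$, then $Z$ is an integral current.
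\item If $Z$ is an integral cycle, then $\M^\alpha(Z)\to\M(Z)$ as $\alpha\to1^-$.
\end{enumerate}
In particular, on integral flat cycles supported in a fixed closed ball, $\M^\alpha$ is equi-coercive and $\Gamma$-converges to~$\M$ as $\alpha\to1^-$.
\end{theorem}

\subsection{Regularity of minimizers}

We write points of $\R^n$ as $y=(x,t)\in\R^k\times\R^d$. We let $D_r$ be the ball of radius $r$ in~$\R^k$, and $\Cy_r:=\set{|x|<r,\ |t|<r}$. We let $P_0$ be the plane $\R^k\times\set0$, oriented by $\tau_0:=e_1\wedge\dots\wedge e_k$ and with multiplicity one, and $G_u$ be the current carried by the graph of a Lipschitz map~$u$. The local flat norm of $T$ in an open set~$O$ at scale $\ell>0$ is
\begin{equation*}
\F_O(T;\ell):=\sup\set*{T(\phi) : \phi\in C^\infty_c(O;\Lambda^k\R^n),\ |\phi|\le\ell,\ |d\phi|\le1}.
\end{equation*}
The following is our main result.

\begin{theorem}[$\eps$-regularity]\label{res:main}
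Let $0<\gamma<\alpha_0<1$ and $A\ge1$. There exist $\eps_*,C>0$, depending only on $n$, $\alpha_0$, $\gamma$ and~$A$, with the following property. Let $\alpha\in[\alpha_0,1)$ and let $T$ be an $\alpha$-minimizer in~$B_2$ such that
\begin{equation*}
|a_T|(B_R)\le A\,R^{k+1-\alpha}\ \text{ for all }R\ge1,
\qquad
\F_{B_1}(T-P_0;1)\le\eps_*.
\end{equation*}
Then $T=G_u$ in $\Cy_{1/2}$ for some $u\colon D_{1/2}\to\R^d$ with $\|u\|_{C^{1,\gamma}(D_{1/2})}\le C$.
\end{theorem}

Thus every $\alpha\in(0,1)$ is covered, with any exponent $\gamma<\alpha$, as in~\cite{CRS10}. We do not assume that $T$ has finite mass or that it is rectifiable. Since the constants do not degenerate as $\alpha\to1^-$, we can transfer regularity from the classical Plateau problem to the fractional one.

\begin{theorem}[Fractional Plateau problem]\label{res:plateau}
Let $\Omega$ be an open ball and let $T_0$ be an integral $k$-current supported in~$\Omega$.
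\begin{enumerate}[(i)]
\item For every $\alpha\in(0,1)$, the problem
\begin{equation}\label{eq:plateau}
\min\set*{\big(|a_T|-|a_{T_0}|\big)(\R^n) : T\in\Ch^\alpha_k,\ \de T=\de T_0,\ \supp T\subset\overline\Omega}
\end{equation}
has a solution. Every solution is an $\alpha$-minimizer in $\Omega\setminus\supp\de T_0$, and there its support has locally finite $\Haus{k+1-\alpha}$ measure.
\item Let $\alpha_i\to1^-$ and let $T_i$ solve~\eqref{eq:plateau} for $\alpha=\alpha_i$. A subsequence converges in the integral flat distance to a mass-minimizing integral current~$T$ with $\de T=\de T_0$. Let $\Sigma$ be the set of points of $\supp T$ near which $T$ is not a smooth submanifold without boundary and of multiplicity one. Let $\gamma\in(0,1)$ and let $O\Subset\Omega\setminus\Sigma$ be open. Then, along the subsequence, $T_i$ is eventually a $C^{1,\gamma}$ submanifold of multiplicity one in~$O$, and it converges to $T$ locally in~$C^{1,\gamma}$.
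\end{enumerate}
\end{theorem}

Suppose that $k\ge2$ and that $\de T_0$ is a smooth closed connected submanifold of multiplicity one. Then $T$ has multiplicity one almost everywhere by~\cite{DDHM}, so $\Sigma\setminus\supp\de T_0$ has dimension at most $k-2$ by Almgren's theorem~\cite{A00}.

\subsection{Strategy of the proofs}

For $\M^\alpha$ there is no maximum principle, and we know of no monotonicity formula. We follow the scheme of De Giorgi~\cite{DG61}, as developed for currents in~\cites{A68,B82,SS82}, and conclude with a Liouville argument of the kind used in~\cites{CRS10,S15}. Three points need new arguments.

First, a bound on $\M^\alpha$ is a linear condition, so it directly gives only fillings with \emph{real} coefficients. We obtain integer fillings by summing nested cubical approximations, and the series converges because $\alpha>0$. The description of these approximations by intersection numbers is classical, see~\cite{W99}. A similar summation over dyadic scales appears in~\cite{Y18}.

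Second, we must show that small excess forces flatness. In the limit this amounts to deducing the positivity of a current from the positivity of its Riesz potential. This implication is false for general currents. We prove it for limits of minimizers by a removable singularity argument of B\^ocher type.

Third, the Lipschitz approximation may miss the whole surface, since a family of balls with small $\sum r_j^{k+1-\alpha}$ can cover a $k$-dimensional disc. We therefore estimate the error in fractional mass and not in~$\Haus k$.

\subsection{Future developments}

We do not estimate the size of the singular set for a fixed~$\alpha$. We also do not treat points of higher multiplicity, boundary regularity, or regularity beyond~$C^{1,\gamma}$. The assumption $d\ge2$ is used in an essential way in \cref{res:deform}(ii) and in \cref{res:rigid}.

\subsection{Organization of the paper}

\cref{sec:prel} contains the linear estimates. In \cref{sec:deform} we prove the deformation theorem and \cref{res:FF}. \cref{sec:min} is devoted to the first properties of minimizers, and \cref{sec:lip} to their Lipschitz approximation. We prove \cref{res:main} in \cref{sec:decay} and \cref{res:plateau} in \cref{sec:plateau}.

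\section{Preliminaries}\label{sec:prel}

\subsection{General notation}

We refer to~\cite{F69} for the theory of currents. Currents have real coefficients unless otherwise stated. We fix $0<\gamma<\alpha_0<1$ and we always let
\begin{equation*}
\alpha\in[\alpha_0,1),\qquad\beta:=1-\alpha,\qquad\kappa:=\alpha_0/n.
\end{equation*}
The constants $c,C>0$ depend only on $n$, $\alpha_0$ and~$\gamma$, and further dependences are shown by subscripts. Along a sequence, the exponent may vary and may tend to~$1$. Accordingly, $I_0$ and $(-\Delta)^0$ denote the identity. We fix a smooth radial mollifier $\varsigma$ supported in the unit ball (of $\R^n$ or $\R^k$), and write $\varsigma_\ell$ for its rescalings.

By the Hahn--Banach Theorem, $\F_O(T;\ell)$ is the minimum of $\ell\,\M(F)+\M(S)$ over all measures $F$, $S$ such that $T=F+\de S$ in~$O$. We set
\begin{equation*}
[T]_R:=\sup\set*{T(\phi):\phi\in C^\infty_c(B_R;\Lambda^k\R^n),\ \Lip(\phi)\le1},
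\qquad
\|T\|_*:=\sum_{j\ge0}2^{-j(n+\alpha)}[T]_{2^j}.
\end{equation*}
Note that $[T]_R\le C\,\F_{B_R}(T;R)$ and $\|\de S\|_*\le C\,\M(S)$.

The kernel of $I_\beta$ is $c_\beta|y|^{\beta-n}$, where $c_\beta$ is comparable to $\beta$, see~\cite{CS23}*{Lemma~4.1}. A dyadic partition of unity shows that $a_T$ is a well-defined distribution whenever $\|T\|_*<+\infty$, that $|a_T(\psi)|\le C_\psi\|T\|_*$ for every test form~$\psi$, and that
\begin{equation}\label{eq:far}
|a_T(y)|+|\nabla a_T(y)|\le C_\delta\,\beta\,\|T\|_*
\quad\text{if }|y|\le1/\delta\text{ and }\dist(y,\supp T)\ge\delta.
\end{equation}
In particular $a_{P_0}=\omega\,\tau_0$, where $\omega=\omega(t)$ is a constant multiple of $|t|^{\beta-d}$ and the constant is comparable to~$\beta$. The number $\theta_\alpha:=|a_{P_0}|(B_1)$ extends to a positive continuous function of $\alpha\in[\alpha_0,1]$. We measure the fractional mass of $T$, together with its tail, by
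\begin{equation*}
\Theta_T(y,r):=r^{-k-\beta}\sup_{R\ge r}\Big(\frac rR\Big)^{n-\alpha/2}|a_T|(B_R(y))
=\sup_{R\ge r}\Big(\frac rR\Big)^{d-1+\alpha/2}\,\frac{|a_T|(B_R(y))}{R^{k+\beta}}.
\end{equation*}
This quantity and the notion of $\alpha$-minimizer are invariant under similarities.

For $p\in\Lambda_k\R^n$ we let $p^\perp:=p-(p\cdot\tau_0)\tau_0$ and $\Phi(p):=|p|-p\cdot\tau_0$. The function $\Phi$ is convex, positively $1$-homogeneous and $2$-Lipschitz, so it acts on measures. For all $s>0$ we have
\begin{gather}
\frac{|p^\perp|^2}{2|p|}\le\Phi(p)\le\frac{4|p-s\tau_0|^2}{s},\label{eq:Phi}\\
\Phi(p+q)-\Phi(p)\le2|q|\min\set*{1,\frac{|p-s\tau_0|+|q|}{s}}.\label{eq:Phi2}
\end{gather}
The upper bounds follow from $\big|\frac p{|p|}-\tau_0\big|\le\frac2s|p-s\tau_0|$ and convexity.

\subsection{Leibniz's rule}

Let $K(z):=-\nabla(c_\beta|z|^{\beta-n})$, so that $|K(z)|\le C\beta|z|^{-n-\alpha}$. For a compactly supported Lipschitz form $\psi$ we set
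\begin{equation*}
d^\alpha\psi(z):=dI_\beta\psi(z)=\int_{\R^n}K(y-z)\wedge(\psi(y)-\psi(z))\,dy.
\end{equation*}
As in~\cite{CS23}*{Lemma~2.3}, we have $|d^\alpha\psi|\le C\Lip(\psi)^\alpha\|\psi\|_{L^\infty}^{1-\alpha}$. If $S$ is a $(k+1)$-current with finite mass and compact support, then $a_{\de S}(\psi)=S(d^\alpha\psi)$. Hence
\begin{equation}\label{eq:kernel}
a_{\de S}(y)=\int_{\R^n}K(y-z)\mathbin{\lrcorner}dS(z)
\quad\text{for }y\notin\supp S,
\end{equation}
where $\lrcorner$ is the adjoint of $\wedge$.

Every cycle $Z\in\Ch_k^\alpha$ bounds such a current~$S$. So $\M^\alpha(Z)<+\infty$ by~\eqref{eq:kernel}, and $a_Z(\R^n)=0$ by testing with dilations of a cut-off. In particular, \eqref{eq:min} is equivalent to
\begin{equation}\label{eq:minPhi}
\big(\Phi(a_{T+Z})-\Phi(a_T)\big)(\R^n)\ge0.
\end{equation}

The next lemma is the analogue for currents of the product rules in~\cites{CS19,CS24}.

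\begin{lemma}[Leibniz's rule]\label{res:leibniz}
Let $S$ be as above and let $a_{\de S}$ be a Radon measure in an open set~$O$.
\begin{enumerate}[(i)]
\item If $\zeta\in\Lip_c(O)$, then $a_{\de(\zeta S)}=\zeta a_{\de S}+g$ with $\|g\|_{L^1}\le C_\zeta\M(S)$.
\item Let $U_\rho$ denote either $B_\rho(y)$ or $\Cy_\rho$, and let $U_{r+\delta}\Subset O$. Then there is $\rho\in(r,r+\delta)$ such that
\begin{equation*}
a_{\de(S\res U_\rho)}=a_{\de S}\res U_\rho+g,
\qquad
\|g\|_{L^1}\le C\delta^{-\alpha}\,\M(S).
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
We integrate the identity
\begin{equation*}
\zeta(z)\,d^\alpha\psi(z)-d^\alpha(\zeta\psi)(z)=\int_{\R^n}(\zeta(z)-\zeta(y))\,K(y-z)\wedge\psi(y)\,dy
\end{equation*}
against $S$. This gives (i), with $g_\zeta(y)=\int(\zeta(z)-\zeta(y))K(y-z)\mathbin{\lrcorner}dS(z)$.

For (ii), let $g_\rho$ be given by the same formula with $\zeta=\chi_{U_\rho}$. Then
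\begin{equation*}
\|g_\rho\|_{L^1}\le C\beta\int\dist(z,\de U_\rho)^{-\alpha}\,d|S|(z),
\end{equation*}
so the mean of $\|g_\rho\|_{L^1}$ over $(r,r+\delta)$ is at most $C\delta^{-\alpha}\M(S)$. At a Lebesgue point of the map $\rho\mapsto g_\rho\in L^1$, we apply (i) with $\zeta=h^{-1}\int_{\rho-h}^\rho\chi_{U_s}\,ds$ and let $h\to0^+$.
\end{proof}

\subsection{Real decompositions}

Let $\varpi(z):=|z|^{\alpha-n}$ for $|z|<2$ and $\varpi(z):=\beta|z|^{-n-\beta}$ for $|z|\ge2$. Then $\|\varpi\|_{L^1}\le C$. We write $\varpi_\ell:=\ell^{-n}\varpi(\cdot/\ell)$.

\begin{lemma}[Real decomposition]\label{res:real}
Let $T$ be a compactly supported $k$-current such that $a_T$ is a Radon measure, and let $\ell>0$. There are integrable currents $F_\ell=\varsigma_\ell*T$ and $S_\ell$, supported within distance $\ell$ of $\supp T$, such that $T=F_\ell+\de S_\ell$ at distance more than $\ell$ from $\supp\de T$, and
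\begin{equation}\label{eq:m}
m_\ell:=\ell|F_\ell|+|S_\ell|\le C\ell^\alpha\,\varpi_\ell*|a_T|.
\end{equation}
Consequently, for $\ell\le r$,
\begin{equation}\label{eq:mint}
\int_{B_r(y)}m_\ell\le C\ell^\alpha r^{k+\beta}\,\Theta_T(y,r),
\qquad
\int_{\R^n}m_\ell\le C\ell^\alpha\,\M^\alpha(T).
\end{equation}
Moreover, $[T]_R\le CR^{k+1}\Theta_T(0,R)$ for all $R>0$, and $\|T\|_*\le C\Theta_T(0,1)$.
\end{lemma}

\begin{proof}
Let $X$ be the radial vector field supported in $\overline{B_1}$ with $\diverg X=\varsigma-\delta_0$. Then $|X|+|z||\nabla X|\le C|z|^{1-n}$. Set $X_\ell:=\ell^{1-n}X(\cdot/\ell)$ and $S_\ell:=\sum_je_j\wedge(X_\ell^j*T)$. Since $\de(e_j\wedge T)+e_j\wedge\de T=-\de_jT$, we have
\begin{equation*}
T-F_\ell=\de S_\ell+\sum_je_j\wedge(X^j_\ell*\de T).
\end{equation*}
We now write $T=(-\Delta)^{\beta/2}a_T$ and move the fractional Laplacian onto the kernels. Its singular integral representation gives $|(-\Delta)^{\beta/2}X|+|(-\Delta)^{\beta/2}\varsigma|\le C\varpi$, and \eqref{eq:m} follows by scaling. Summing over dyadic annuli we get~\eqref{eq:mint}.

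Finally, if $\phi$ is supported in $B_R$ and $\Lip(\phi)\le1$, then $|(-\Delta)^{\beta/2}\phi(y)|\le CR^\alpha(1+|y|/R)^{-n-\beta}$. This gives the bound on $[T]_R$. Hence $[T]_R\le CR^{n+\alpha/2}\Theta_T(0,1)$ for $R\ge1$, which gives the bound on~$\|T\|_*$.
\end{proof}

\begin{remark}[Limits of sequences]\label{rem:limits}
Let $T_i\in\Ch_k^{\alpha_i}$, with $\alpha_i\to\alpha\in[\alpha_0,1]$ and $\Theta_{T_i}(0,1)$ bounded. The tails in the previous estimates are then uniformly small. So, up to a subsequence, $a_{T_i}\weakto a$ as measures and $T_i\to T$ as distributions, with $T=(-\Delta)^{\beta/2}a$ and $a=I_\beta T$. If $\de T_i=0$ in~$O$, then $\F_{O'}(T_i-T;1)\to0$ for all $O'\Subset O$. Indeed, $\varsigma_\ell*T_i$ converges locally uniformly for each~$\ell$, while the corresponding currents $S_\ell$ have mass $O(\ell^{\alpha_0})$ in~$O'$, uniformly in~$i$.
\end{remark}

\section{Deformation, compactness and \texorpdfstring{$\Gamma$}{Gamma}-convergence}\label{sec:deform}

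\subsection{From real to integer decompositions}

Let $Q$ be a $d$-dimensional cube parallel to the axes and let $e$ be a unit $k$-vector orthogonal to it. The \emph{intersection number}
\begin{equation*}
N^T_Q(z):=\int_{z+Q}T\cdot e\,d\Haus d
\end{equation*}
is a convolution, so it is defined as a distribution in~$z$ for every $k$-current~$T$. If $T=F+\de S$ in~$O$, the Divergence Theorem gives
\begin{equation}\label{eq:N}
|N^T_Q(z)|\le\int_{z+Q}|F|\,d\Haus d+\int_{z+\de Q}|S|\,d\Haus{d-1}
\end{equation}
in the sense of measures on $\set{z:z+Q\subset O}$. For an integral polyhedral chain, $N_Q^T$ is an integrable function with integer values. These chains are dense among integral flat chains~\cite{F69}*{4.2.21--4.2.22}. By~\eqref{eq:N}, the same is therefore true for every integral flat chain.

\begin{theorem}[Deformation]\label{res:deform}
Let $T$ be an integral flat $k$-chain with $\de T=0$ in an open set~$O$.
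\begin{enumerate}[(i)]
\item Let $\ell>0$ and assume that the series below converges. Then $T=F+\de S$ at distance more than $5\sqrt n\,\ell$ from $\R^n\setminus O$, where $F$ is an integer combination of $k$-cells of a grid of mesh~$\ell$, the current $S$ is integer rectifiable, and
\begin{equation*}
\ell\,\M(F)\le C\,\F_O(T;\ell),
\qquad
\M(S)\le C\sum_{j\ge1}\F_O(T;2^{-j}\ell).
\end{equation*}
Both $F$ and $S$ are supported within distance $C\ell$ of $\supp T$.
\item If $T=F+\de S$ in $O$ for some locally bounded functions $F$ and $S$, then $T=0$ in~$O$.
\end{enumerate}
\end{theorem}

\begin{proof}
We divide the proof into three steps.

\smallskip
\textit{Step~1: cubical approximations}. Let $\ell_j:=2^{-j}\ell$ and $z\in[0,\ell)^n$. Let $\mathcal G_j^*$ be the cubical complex with vertices $z+\ell_j\Z^n$, and let $\mathcal G_j$ be the dual complex, whose vertices are the centers of the $n$-cubes of~$\mathcal G^*_j$. Each oriented cell $\sigma$ of $\mathcal G_j$ has a dual cell $\sigma^*$ of complementary dimension. For a smooth compactly supported current $Y$ of any dimension, we set
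\begin{equation*}
\Pi_jY:=\sum_{\dim\sigma=\dim Y}\Big(\int_{\sigma^*}Y\cdot\vec\sigma\Big)\,[\![\sigma]\!].
\end{equation*}
Then $\de\Pi_j=\Pi_j\de$ by the Divergence Theorem. The mean in $z$ of $\M(\Pi_jY)$ is at most $C\|Y\|_{L^1}$ by Fubini's Theorem. Moreover, $\Pi_jY\to Y$ as distributions, since $\Pi_jY(\phi)$ is a Riemann sum.

Every flat chain has the form $Y_1+\de Y_2$ with $Y_1,Y_2\in L^1$, see~\cite{F69}*{4.1.18}. By density, $T_j:=\Pi_jT$ is defined for a.e.\ $z$ and satisfies $\de T_j=\Pi_j\de T$. Also, $T_j(\phi)\to T(\phi)$ in $L^1(dz)$ for each test form~$\phi$. The coefficients of $T_j$ are intersection numbers of~$T$, so they are integers.

Let $T_j'$ be the part of $T_j$ carried by the cells at distance more than $2\sqrt n\,\ell$ from $\R^n\setminus O$. By~\eqref{eq:N}, the mean in $z$ of $\ell_j\M(T'_j)$ is at most $C\F_O(T;\ell_j)$. We can thus fix $z$ such that
\begin{equation*}
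\ell\,\M(T'_0)\le C\F_O(T;\ell),
\qquad
\sum_{j\ge1}\ell_j\,\M(T'_j)\le C\sum_{j\ge1}\F_O(T;\ell_j),
\end{equation*}
and such that a subsequence of $T_j$ converges to $T$ on a countable dense set of test forms.

\smallskip
\textit{Step~2: proof of (i)}. Consider the periodic perturbation of the identity of $\R$ which equals $2s$ on $[-\frac14,\frac14]$, equals $\frac12$ on $[\frac14,\frac34]$, and commutes with integer translations. Applying it in each coordinate, after a translation by $z$ and a dilation by~$\ell_j$, we obtain a $2$-Lipschitz map $\pi_j$ with $|\pi_j(y)-y|\le\sqrt n\,\ell_j/4$.

The map $\pi_j$ sends a $k$-cell $\sigma'$ of $\mathcal G_{j+1}$ onto the $k$-cell $\sigma$ of $\mathcal G_j$ if $(\sigma')^*\subset\sigma^*$, and it collapses all other $k$-cells. Since $\sigma^*$ is the union of these cells $(\sigma')^*$, we have $T_j=(\pi_j)_\#T_{j+1}$. By the homotopy formula~\cite{F69}*{4.1.9}, in the region considered in~(i) we get
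\begin{equation*}
T_{j+1}-T_j=\de S_{j+1},
\qquad
\M(S_{j+1})\le C\ell_{j+1}\M(T'_{j+1}),
\end{equation*}
with $S_{j+1}$ integer rectifiable. The series $S:=\sum_{j\ge1}S_j$ converges in mass, and (i) holds with $F:=T_0'$.

\smallskip
\textit{Step~3: proof of (ii)}. By~\eqref{eq:N}, on compact subsets of $O$ the coefficients of $T_j$ are $O(\ell_j^{d-1})$. Since $d\ge2$ and they are integers, they vanish for large~$j$. Hence $T=0$ in~$O$.
\end{proof}

\begin{corollary}[Local filling]\label{res:fill}
Let $O'\Subset O$ be open sets, and let $T$ be an integral flat $k$-chain with $\de T=0$ in~$O$. Assume that $\F_O(T;\ell)\le\min\set{E\ell^\alpha,f}$ for all $\ell\in(0,1]$, where $0<f\le c_{O,O'}$. Then $T=\de S$ in $O'$ for an integer rectifiable current $S$ with $\M(S)\le CEf^\kappa$.
\end{corollary}

\begin{proof}
We apply \cref{res:deform}(i) with $\ell$ equal to a large multiple of $f^{1/(k+1)}$. Then $\M(F)<\ell^k$, so $F=0$. Moreover, $\M(S)\le CE\ell^\alpha\le CEf^\kappa$.
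\end{proof}

When we apply \cref{res:fill} to the difference between $T$ and a plane or a graph, we tacitly restrict the latter to a large ball.

\subsection{Proof of \texorpdfstring{\cref{res:FF}}{Theorem 1.1}}

Let $Z\in\Ch^\alpha_k$ be a cycle. By~\eqref{eq:mint} and \cref{res:deform}(i) with $O=\R^n$, for every $\ell>0$ we can write
\begin{equation}\label{eq:global}
Z=F+\de S,
\qquad
\ell\,\M(F)+\M(S)\le C\ell^\alpha\,\M^\alpha(Z),
\end{equation}
with $F$ an integral cubical cycle of mesh~$\ell$. If $\ell^{k+\beta}$ is a large multiple of $\M^\alpha(Z)$, then $F=0$. This proves~(i).

In~(ii), by~\eqref{eq:global} the sequence lies within integral flat distance $C\ell^{\alpha_0}$ of a family of integral cycles with bounded masses and supports, for each $\ell\le1$. Such a family is precompact~\cite{F69}*{4.2.17}. So the sequence is totally bounded, and a subsequence converges to an integral flat cycle~$Z$ by completeness~\cite{F69}*{4.1.24}. For every test form $\psi$ we have $Z_i(I_{\beta_i}\psi)\to Z(I_\beta\psi)$, which gives the lower bound. If $\alpha=1$, then $Z$ has finite mass, so it is integer rectifiable~\cite{F69}*{4.2.16}.

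To prove~(iii), note that any compactly supported current $T$ of finite mass satisfies $|a_T|\le I_\beta|T|$, and $I_\beta|T|\weakto|T|$ as $\beta\to0^+$ by~\cite{CS23}*{Lemma~4.8}. Together with the lower bound, this gives
\begin{equation}\label{eq:pointwise}
\lim_{\alpha\to1^-}|a_T|(B_R)=\M(T)\quad\text{if }\supp T\subset B_R.
\end{equation}
If $T=Z$ is a cycle, then $|a_Z|(\R^n\setminus B_R)=O(\beta)$ for large $R$ by~\eqref{eq:kernel}, and (iii) follows. \qed

\section{First properties of minimizers}\label{sec:min}

\subsection{Comparison and clearing out}

We begin with a cut-and-paste inequality.

\begin{lemma}[Comparison]\label{res:comparison}
Let $T$ be an $\alpha$-minimizer in $\Omega$ and let $B_{r+\delta}(y)\Subset\Omega$. Let $S$ be integer rectifiable with compact support, let $T':=T-\de S$, and assume that $a_{T'}$ is a Radon measure near $\overline{B_{r+\delta}(y)}$. Then
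\begin{equation*}
|a_T|(B_r(y))\le|a_{T'}|(B_{r+\delta}(y))+C\delta^{-\alpha}\M(S),
\end{equation*}
and the same inequality holds with $\Phi(\cdot)$ in place of $|\cdot|$.
\end{lemma}

\begin{proof}
Let $\rho$ and $g$ be given by \cref{res:leibniz}(ii), and let $Z:=-\de(S\res B_\rho(y))$. Then $a_{T+Z}+g$ equals $a_{T'}$ in $B_\rho(y)$ and $a_T$ outside. We conclude by~\eqref{eq:min} and~\eqref{eq:minPhi}.
\end{proof}

\begin{proposition}[Clearing out]\label{res:clear}
There is $\eps_1=\eps_1(n,\alpha_0)>0$ such that the following hold.
\begin{enumerate}[(i)]
\item If $T$ is an $\alpha$-minimizer in $B_r(y)$ and $\Theta_T(y,r)\le\eps_1$, then $T=0$ in $B_{r/2}(y)$.
\item Let $T_i\to T$ be as in \cref{rem:limits}, with $T_i$ an $\alpha_i$-minimizer in~$\Omega$. Then every compact subset of $\Omega\setminus\supp T$ is disjoint from $\supp T_i$ for large~$i$.
\end{enumerate}
\end{proposition}

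\begin{proof}
Let $T$ be an $\alpha$-minimizer in $B_2$. Set $E:=\Theta_T(0,1)$ and $f:=\F_{B_1}(T;1)$, so that $f\le CE$. Assume $f\le c$. By~\eqref{eq:mint} and \cref{res:fill}, there is an integer rectifiable $S$ with $\M(S)\le CEf^\kappa$ such that $T':=T-\de S$ vanishes in~$B_{1/2}$. By~\eqref{eq:far}, $|a_{T'}|\le CE$ in $B_{1/3}$. So \cref{res:comparison} gives
\begin{equation*}
|a_T|(B_R)\le CER^n+CR^{-\alpha}Ef^\kappa\quad\text{for }R\le1/8.
\end{equation*}
Therefore, for every $s\in(0,\frac18)$,
\begin{equation}\label{eq:onestep}
\Theta_T(0,s)\le CE\big(s^{d-1+\alpha/2}+s^{-n}f^\kappa\big).
\end{equation}

\textit{Proof of (i)}. We fix $s$ small. By~\eqref{eq:onestep}, if $E$ is small, then $\Theta_T(0,s)\le s^{d-1+\alpha/4}E$. For $y'\in B_{r/2}(y)$ we have $\Theta_T(y',r/4)\le C\eps_1$, so we can iterate this estimate at~$y'$. We find
\begin{equation*}
|a_T|(B_R(y'))\le C_r\,R^{n-3\alpha/4}\quad\text{for all }R\le r/4.
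\end{equation*}
Since $n-\frac{3\alpha}4>n-\alpha$, the function $m_\ell$ in~\eqref{eq:m} is bounded in $B_{r/2}(y)$. Hence $T=0$ there, by \cref{res:deform}(ii).

\textit{Proof of (ii)}. We rescale a small ball around a point of $\Omega\setminus\supp T$ to~$B_2$. Then $E$ is bounded along the sequence and $f\to0$. By~\eqref{eq:onestep}, for some fixed $s$ we have $\Theta_{T_i}(0,s)\le\eps_1$ for large~$i$. We conclude by~(i).
\end{proof}

By~(i), at every $y\in\supp T\cap\Omega$ we have $\limsup_{r\to0^+}r^{-k-\beta}|a_T|(B_r(y))\ge\eps_1$. By~\cite{F69}*{2.10.19}, it follows that
\begin{equation}\label{eq:haus}
\Haus{k+\beta}\res\supp T\le C|a_T|\quad\text{in }\Omega.
\end{equation}

\begin{remark}[Projection]\label{rem:proj}
Let $T$ be an integral flat chain with $\de T=0$ in $\Cy_r$. Assume that $\supp T\cap\Cy_r\subset\set{|t|<cr}$ and $\F_{\Cy_r}(T-P_0;r)\le cr^{k+1}$, with $c$ small. By the Constancy Theorem~\cite{F69}*{4.1.7}, the projection of $T\res\Cy_r$ onto $\R^k$ is a multiple of $[\![D_r]\!]$. The multiplicity is an intersection number of $T$ and is close to~$1$, so it equals~$1$. In particular, $\supp T\cap\Cy_r$ meets every vertical fiber over~$D_r$.
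\end{remark}

\subsection{Small excess implies flatness}

We call $\Phi(a_T)$ the \emph{excess measure} of~$T$. The next result shows that smallness of the excess propagates both flatness and multiplicity one to smaller scales.

\begin{proposition}[Height bound]\label{res:rigid}
For every $\eta>0$ there is $L\ge1$, depending only on $n$, $\alpha_0$ and $\eta$, with the following property. Let $T$ be an $\alpha$-minimizer in $B_{Lr}(y)$, with $y=(x,t)\in\supp T$. Assume that
\begin{equation*}
\Theta_T(y,R)\le\tfrac32\theta_\alpha\ \text{ for }r\le R\le Lr,
\qquad
\Phi(a_T)(B_{Lr}(y))\le r^{k+\beta}/L.
\end{equation*}
Then $\Theta_T(y,R)\le\frac32\theta_\alpha$ also for $\frac r2\le R\le r$, and $|t'-t|\le\eta r$ for all $(x',t')\in\supp T\cap B_r(y)$.
\end{proposition}

\begin{proof}
We may take $y=0$ and $r=1$. Suppose that $T_i$ is a counterexample with $L=i$ and exponent $\alpha_i\to\alpha\in[\alpha_0,1]$. By \cref{rem:limits} and the bound on the excess, up to a subsequence,
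\begin{equation*}
|a_{T_i}|\weakto\lambda,\qquad a_{T_i}\weakto\lambda\tau_0,\qquad T_i\to\mu\tau_0.
\end{equation*}
Here $\lambda\ge0$, $\mu=(-\Delta)^{\beta/2}\lambda$ and $\lambda=I_\beta\mu$. Moreover,
\begin{equation}\label{eq:growth}
\lambda(B_R)\le\tfrac32\theta_\alpha R^{k+\beta}\quad\text{for all }R\ge1.
\end{equation}

\smallskip
\textit{Step~1: $\mu$ is a non-negative measure}. This is clear if $\beta=0$, so let $\beta>0$. Let $\Sigma:=\supp\mu$. For $y'\in\Sigma$ and $s>0$, \cref{res:clear}(i) gives $\Theta_{T_i}(y',s)\ge\eps_1$ for large~$i$. Very large radii contribute little to this supremum, uniformly in~$i$, so the bound passes to~$\lambda$. As in~\eqref{eq:haus}, $\Sigma$ has locally finite $\Haus{k+\beta}$ measure. Since $2\beta<d$, we get $\Haus{n-\beta}(\Sigma)=0$.

Outside $\Sigma$, the measure $\lambda=I_\beta\mu$ has a smooth density $w\ge0$. Let $\lambda_s:=\lambda\res\Sigma$. Since $\mu=0$ outside $\Sigma$, we have
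\begin{equation}\label{eq:super}
(-\Delta)^{\beta/2}w(y)=c'\int|y-z|^{-n-\beta}\,d\lambda_s(z)\ge0
\quad\text{for }y\notin\Sigma,
\end{equation}
with $c'>0$. For $M>0$, the function $w_M:=\min\set{w,M}$ is bounded and is locally Lipschitz outside~$\Sigma$. There it satisfies $(-\Delta)^{\beta/2}w_M\ge0$, as one sees from~\eqref{eq:super} if $w(y)\le M$, and directly otherwise.

Let $0\le\phi\in C^\infty_c(\R^n)$. We cover $\Sigma\cap\supp\phi$ by finitely many balls with $\sum r_j^{n-\beta}$ small, and take the maximum of the corresponding cut-offs. This gives Lipschitz functions $0\le\chi_m\le1$ which equal $1$ near $\Sigma\cap\supp\phi$ and tend to $0$ in $W^{\beta,1}(\R^n)$. Since $w_M$ is bounded,
\begin{equation*}
\int w_M\,(-\Delta)^{\beta/2}\phi\,dy=\lim_{m\to+\infty}\int w_M\,(-\Delta)^{\beta/2}\big((1-\chi_m)\phi\big)\,dy\ge0.
\end{equation*}
Letting $M\to+\infty$, we find that $(-\Delta)^{\beta/2}w$ is a non-negative Radon measure on~$\R^n$. So the right-hand side of~\eqref{eq:super} is integrable on $B_R\setminus\Sigma$ for every~$R$. Since $\Sigma$ is Lebesgue negligible and $|z|^{-n-\beta}$ is not integrable at the origin, Tonelli's Theorem forces $\lambda_s=0$. Hence $\mu=(-\Delta)^{\beta/2}w\ge0$.

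\smallskip
\textit{Step~2: conclusion}. Since $\de(\mu\tau_0)=0$, the measure $\mu$ is the product of the Lebesgue measure on $\R^k$ and a measure $\mu_0\ge0$ on $\R^d$. By \cref{rem:limits} and~\eqref{eq:N}, the intersection numbers of $T_i$ converge in $L^1_{\rm loc}$. So $\mu_0(z+Q)\in\Z$ for every cube $Q\subset\R^d$ and a.e.~$z$. Thus $\mu\tau_0$ is a sum of translates of~$P_0$.

Each of these planes contributes $\theta_\alpha$ to $\lim_{R\to+\infty}R^{-k-\beta}\lambda(B_R)$. By~\eqref{eq:growth}, there is at most one. By \cref{res:clear}(ii) we have $0\in\supp\mu$, so $\mu\tau_0=P_0$. The same result gives the height bound for large~$i$. Finally, $R^{-k-\beta_i}|a_{T_i}|(B_R)\to\theta_\alpha$ uniformly for $R\in[\frac12,1]$, which gives the bound on $\Theta_{T_i}$. This is a contradiction.
\end{proof}

\section{Lipschitz approximation}\label{sec:lip}

\subsection{The fractional mass of a graph}

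Let $h\colon\R^k\to\R^d$ be Lipschitz with compact support. We write $a_h:=a_{G_h}$ and $\delta_zh(x):=h(x+z)-h(x)$. We identify $\nabla h$, isometrically, with the part of $\tau(\nabla h):=\bigwedge_j(e_j+\de_jh)$ which is linear in~$h$. If $h_0,h_1$ are Lipschitz and $h_s:=(1-s)h_0+sh_1$, the homotopy formula reads
\begin{equation}\label{eq:ruled}
(G_{h_1}-G_{h_0})(\phi)=\int_0^1\int_{\R^k}d\phi(x,h_s(x))\cdot\big((h_1-h_0)\wedge\tau(\nabla h_s)\big)\,dx\,ds.
\end{equation}

Let $\mathcal P_t(z):=c_\beta(|z|^2+|t|^2)^{\frac{\beta-n}2}/\omega(t)$. This is a probability density on $\R^k$ at scale~$|t|$. We set
\begin{gather*}
\Xi[h](x,t):=\mathcal P_t*\nabla h(x),
\qquad
\D h(x,t):=\beta\int_{\R^k}\frac{|\delta_zh(x)|}{(|z|+|t|)^{n+\alpha}}\,dz,\\
\|g\|_\omega^2:=\int_{\R^n}\frac{|g|^2}{\omega}\,dx\,dt,
\qquad
[h]_\alpha^2:=\int_{\R^k}|\xi|^{1+\alpha}|\hat h(\xi)|^2\,d\xi.
\end{gather*}
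We shall often use that $\omega\ge c_R\,\beta$ on $\set{|t|\le R}$ and that $\int_{\set{|t|<R}}\omega\,dt\le C_R$.

\begin{lemma}[Graphs]\label{res:graph}
Let $\Lip(h)\le\frac12$ and $\tilde a_h(x,t):=a_h(x,h(x)+t)$. Then
\begin{gather}
|\tilde a_h-\omega\tau_0|\le C\D h\le C\Lip(h)\,\omega,
\qquad
|\tilde a_h^\perp-\omega\,\Xi[h]|\le C\Lip(h)\,\D h,\label{eq:graph1}\\
\|\D h\|_\omega\le C[h]_\alpha,
\qquad
\|\omega\,\Xi[h]\|_\omega=c_\alpha[h]_\alpha,
\quad\text{with }c\le c_\alpha\le C.\label{eq:graph2}
\end{gather}
\end{lemma}

\begin{proof}
We compare $G_h$ with the horizontal plane through $(x,h(x))$. By~\eqref{eq:kernel} and~\eqref{eq:ruled},
\begin{equation*}
\tilde a_h(x,t)-\omega(t)\tau_0=\int_0^1\int_{\R^k}K(-z,t-s\delta_zh)\mathbin{\lrcorner}\big(\delta_zh\wedge\tau(s\nabla h(x+z))\big)\,dz\,ds.
\end{equation*}
Since $|\delta_zh|\le|z|/2$, the argument of $K$ has length comparable to $|z|+|t|$. This gives the first estimate in~\eqref{eq:graph1}. Setting $s=0$ in the integrand changes the integral by at most $C\Lip(h)\D h$. The component orthogonal to $\tau_0$ of the resulting linear expression is $\omega\,\Xi[h]$, by an integration by parts. This gives the second estimate.

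By the Cauchy--Schwarz inequality,
\begin{equation*}
\frac{(\D h)^2}{\omega}\le C\beta\int_{\R^k}\frac{|\delta_zh|^2}{|z|\,(|z|+|t|)^{n+\alpha}}\,dz.
\end{equation*}
Hence $\|\D h\|_\omega^2\le C\beta\iint|\delta_zh|^2|z|^{-k-1-\alpha}\,dz\,dx\le C[h]_\alpha^2$. Finally, write the Fourier transform of $\mathcal P_t$ as $q(|t||\xi|)$. By Plancherel's Theorem the identity in~\eqref{eq:graph2} holds, and $c_\alpha^2$ is comparable to $\beta\int_0^{+\infty}q(s)^2s^{\beta-1}\,ds$. This is comparable to~$1$, because $|q|\le1$, $|q(s)-1|\le Cs$ and $|q(s)|\le C/s$.
\end{proof}

\subsection{The multi-scale assumption}

Given an oriented $k$-plane $P$ with orientation $\tau_P$, we set
\begin{equation*}
\E(T,P,y,r):=\frac{(|a_T|-\tau_P\cdot a_T)(B_r(y))}{r^{k+\beta}}+\bigg(\frac{\F_{B_r(y)}(T-P;r)}{r^{k+1}}\bigg)^2.
\end{equation*}
Fix $A\ge1$. Let $\eps\in(0,1]$ and $R_0:=\eps^{-1/\gamma}$. We say that $T$ satisfies $(H_\eps)$ if it is an $\alpha$-minimizer in $B_{R_0}$ and
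\begin{equation*}
\Theta_T(0,R_0)\le A,
\qquad
\E(T,P_0,0,R)\le\eps^2R^{2\gamma}\ \text{ for }1\le R\le R_0.
\end{equation*}
In this case, for $1\le R\le R_0$, the image $T_R$ of $T$ under $y\mapsto y/R$ satisfies $(H_{\eps R^\gamma})$. Note that $R_0^{-\alpha}\le\eps$. Until the end of \cref{subsec:blowup}, constants may depend on~$A$.

\begin{lemma}\label{res:H}
Let $T$ satisfy $(H_\eps)$.
\begin{enumerate}[(i)]
\item We have $\|T-P_0\|_*\le C\eps$. For $1\le R\le R_0$, the terms of this series with $2^j\ge R$ contribute at most $C\eps/R$.
\item We have $\Theta_T(0,R)\le C$ for $1\le R\le R_0$. Moreover, $\big|\int\psi\,d|a_T|-\int\psi\,\omega\,dy\big|\le C_\psi\eps$ for all $\psi\in C^\infty_c(B_{R_0})$.
\item Let $N\ge1$ and $\eps\le c_N$. Then $\supp T\cap B_N\subset\set{|t|<1/N}$, and $\Theta_T(y,R)\le\frac32\theta_\alpha$ whenever $|y|\le N$ and $1/N\le R\le N$.
\end{enumerate}
\end{lemma}

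\begin{proof}
For $R\le R_0$ we have $[T-P_0]_R\le C\eps R^{k+1+\gamma}$. For $R\ge R_0$, \cref{res:real} gives $[T-P_0]_R\le CR_0^{k+1}(R/R_0)^{n+\alpha/2}$. Summing, we get~(i).

The second claim in (ii) follows from (i) and from $|a_T|=\tau_0\cdot a_T+\Phi(a_T)$. Applying it to $T_R$ with a fixed cut-off, we get $|a_T|(B_R)\le CR^{k+\beta}$ for $1\le R\le R_0/2$. This gives the first claim.

Finally, (iii) follows by contradiction from (i), (ii) and \cref{res:clear}(ii). Here we use that $|a_{P_0}|(B_R(y))\le\theta_\alpha R^{k+\beta}$ for all $y$ and~$R$.
\end{proof}

\subsection{The approximation theorem}

We can now replace $T$ by a graph, with an error of second order in fractional mass.

\begin{theorem}[Lipschitz approximation]\label{res:lip}
There is $\eps_0>0$ with the following property. If $T$ satisfies $(H_\eps)$ with $\eps\le\eps_0$, then $T=G_u+\de W$ in $\Cy_3$, where $u\colon\R^k\to\R^d$ is supported in $D_5$, the current $W$ is integer rectifiable with compact support, and
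\begin{equation*}
\Lip(u)\le\tfrac14,\qquad
\|u\|_{L^2}+[u]_\alpha\le C\eps,\qquad
\M(W)\le C\eps^{2+2\kappa},\qquad
|a_{\de W}|(\Cy_{5/2})\le C\eps^2.
\end{equation*}
Moreover,
\begin{equation}\label{eq:split}
a_T=a_u+a_{\de W}+b\ \text{ in }\Cy_{5/2},
\qquad
|b|+|\nabla b|\le C\beta\eps.
\end{equation}
\end{theorem}

\begin{proof}
Let $\eta>0$ be a small constant, to be fixed in Step~4, and let $L$ be given by \cref{res:rigid}. The constants denoted by $C_0$ do not depend on~$\eta$, while $C$ and $\eps_0$ may depend on it.

\smallskip
\textit{Step~1: construction of the graph}. Let $\Sigma:=\supp T\cap\Cy_8$. For $y\in\Sigma$ we define
\begin{equation*}
r(y):=\sup\set*{r\in(0,24]:\Phi(a_T)(B_{Lr}(y))>r^{k+\beta}/L},
\end{equation*}
with $\sup\varnothing=0$. Then $r(y)^{k+\beta}\le L\,\Phi(a_T)(B_{Lr(y)}(y))\le C\eps^2$. Starting from \cref{res:H}(iii), we apply \cref{res:rigid} at smaller and smaller radii $r>r(y)$. We obtain $\Theta_T(y,R)\le\frac32\theta_\alpha$ for all positive $R\in[r(y),24]$, and
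\begin{equation*}
|t'-t|\le2\eta\big(|x'-x|+r(y)\big)
\quad\text{for all }y=(x,t),\ y'=(x',t')\in\Sigma.
\end{equation*}
We define the components of $h\colon\R^k\to\R^d$ by
\begin{equation*}
h_m(x):=\inf_{y'\in\Sigma}\set*{t'_m+2\eta\big(|x-x'|+r(y')\big)}.
\end{equation*}
Then $\Lip(h)\le C_0\eta$ and, if $\eta$ is small,
\begin{equation}\label{eq:close}
|t-h(x)|\le r(y)\quad\text{for all }y=(x,t)\in\Sigma.
\end{equation}
By \cref{res:H}(iii) and \cref{rem:proj}, the current $T\res\Cy_8$ projects onto $[\![D_8]\!]$, and $|h|\le\eta$ on~$D_8$.

By Vitali's Covering Lemma, there are $y_j\in\Sigma$, with $r_j:=r(y_j)>0$, such that the balls $B_{Lr_j}(y_j)$ are disjoint and each $y\in\Sigma$ with $r(y)>0$ lies in some $B_{5Lr_j}(y_j)$ with $r(y)\le2r_j$. Let $U_j$ be the ball with center $y_j$ and radius $(5L+25)r_j$. We have
\begin{equation}\label{eq:bad}
\sum_jr_j^{k+\beta}\le C\eps^2,
\qquad
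\Theta_T(y_j,r_j)\le C.
\end{equation}

\smallskip
\textit{Step~2: a real filling of the error}. We claim that, for every $k$-form $\phi\in C^\infty_c(\Cy_7)$,
\begin{equation}\label{eq:star}
|(T-G_h)(\phi)|\le C\sum_jr_j^{k+1}\sup_{U_j}|d\phi|.
\end{equation}
Let $\delta$ be a small dyadic number and let $h_\delta$ be a mollification of $h$ with $|h_\delta-h|\le\delta/4$. Consider the linear homotopy between $\pi(x,t):=(x,h_\delta(x))$ and the identity. Its homotopy operator $\mathcal H$ satisfies $\phi-\pi^*\phi=d\mathcal H\phi+\mathcal Hd\phi$. Let $\psi:=\mathcal Hd\phi$ and $s(y):=|t-h_\delta(x)|$. Since $\pi$ has rank~$k$, we have $d\psi=d\phi$. Moreover, $|\psi(y)|\le Cs(y)\sup_{B_{s(y)}(y)}|d\phi|$.

We multiply all these forms by a cut-off in $t$ which is supported in $\set{|t|<8}$ and equals $1$ for $|t|\le1$. Since $T\res\Cy_8$ has no boundary in $\Cy_8$ and projects onto $[\![D_8]\!]$, we get $(T-G_{h_\delta})(\phi)=T(\psi)$.

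Take a smooth partition of unity $1=\sum_\ell\chi_\ell$, indexed by the dyadic numbers $\ell\ge\delta$, with $|\nabla\chi_\ell|\le C/\ell$. We choose $\chi_\delta$ supported in $\set{s<2\delta}$, and $\chi_\ell$ supported in $\set{\ell/2<s<2\ell}$ for $\ell>\delta$. By~\eqref{eq:mint}, $|T(\chi_\delta\psi)|\le C_\phi\delta^\alpha$.

Let $\ell>\delta$. By~\eqref{eq:close}, every $y\in\Sigma\cap\supp\chi_\ell$ has $r(y)\ge\ell/4$. So it lies in some $B_{5Lr_j}(y_j)$ with $r_j\ge\ell/8$. We multiply $\chi_\ell\psi$ by a further cut-off, with gradient at most $C/\ell$, which equals $1$ near $\Sigma\cap\supp\chi_\ell$ and is supported within distance $\ell$ of it. This does not change $T(\chi_\ell\psi)$. Writing $T=F_\ell+\de S_\ell$ and using~\eqref{eq:mint} and~\eqref{eq:bad}, we get
\begin{equation*}
|T(\chi_\ell\psi)|\le C\sum_{r_j\ge\ell/8}\sup_{U_j}|d\phi|\int_{U_j}m_\ell
\le C\sum_{r_j\ge\ell/8}\ell^\alpha\,r_j^{k+\beta}\sup_{U_j}|d\phi|.
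\end{equation*}
Summing over $\ell$ and letting $\delta\to0^+$, we obtain~\eqref{eq:star}.

By the Hahn--Banach Theorem, there are measures $V_j$ supported in $\overline{U_j}$, with $\M(V_j)\le Cr_j^{k+1}$, such that $T-G_h=\de V$ in $\Cy_7$ for $V:=\sum_jV_j$. In particular, $\M(V)\le C\eps^2$.

\smallskip
\textit{Step~3: the fractional mass of the error}. We test the last identity with the forms $\chi(t)\,t_m\,g(x)\,dx_1\wedge\dots\wedge dx_k$, where $\chi$ is a cut-off and $|g|\le1$. Their differentials are bounded independently of $\nabla g$, so $\|h\|_{L^1(D_7)}\le C\eps$.

We now multiply $h$ by a cut-off which is supported in $D_7$ and equals $1$ on~$D_6$, and keep the name~$h$. We still have $\Lip(h)\le C_0\eta$. The current $Y:=T-G_h-\de V$ vanishes in $\Cy_6$, and $\|Y\|_*\le C\eps$ by \cref{res:H}(i) and~\eqref{eq:ruled}. So, by~\eqref{eq:far},
\begin{equation}\label{eq:split0}
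a_T=a_h+a_{\de V}+a_Y,\qquad|a_Y|\le C\beta\eps\quad\text{in }\Cy_5.
\end{equation}
By~\eqref{eq:bad} and~\eqref{eq:graph1}, it follows that $|a_{\de V}|(3U_j\cap\Cy_5)\le Cr_j^{k+\beta}$.

Let $\psi$ be a test form supported in $\Cy_5$, with $|\psi|\le1$ and $\Lip(\psi)\le1/\ell$. Let $\zeta_j$ be a cut-off between $2U_j$ and $3U_j$, and let $\zeta:=\max\set{\zeta_j:r_j\ge\ell}$, with $\max\varnothing=0$. Then $|a_{\de V}(\zeta\psi)|\le C\eps^2$. We also have
\begin{equation*}
|d^\alpha((1-\zeta)\psi)|\le Cr_j^{-\alpha}\quad\text{on }\overline{U_j},\text{ for every }j.
\end{equation*}
Indeed, if $r_j\ge\ell$ the form $(1-\zeta)\psi$ vanishes on $2U_j$, and if $r_j<\ell$ its Lipschitz constant is at most $C/r_j$. Hence $|a_{\de V}((1-\zeta)\psi)|\le C\sum_jr_j^{k+1-\alpha}\le C\eps^2$. We conclude that
\begin{equation}\label{eq:V}
|a_{\de V}|(\Cy_5)\le C\eps^2.
\end{equation}

\smallskip
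\textit{Step~4: the energy of the graph}. By~\eqref{eq:split0} and~\eqref{eq:V}, $\int_{\Cy_5}\Phi(a_h+a_Y)\le C\eps^2$. By~\eqref{eq:graph1}, $|a_h+a_Y|\le C\omega(t-h(x))$ in $\Cy_5$. So~\eqref{eq:Phi} gives
\begin{equation}\label{eq:perp}
\int_{D_5\times\set{|t|<1}}\frac{|\tilde a_h^\perp|^2}{\omega}\,dx\,dt\le C\eps^2.
\end{equation}
Let $\zeta_0$ be a cut-off between $D_4$ and $D_5$. Set $\zeta:=\zeta_0^{n+1}$ and $u:=\zeta h$, so that $\Lip(u)\le C_0\eta$. Since $\delta_zu=\zeta\,\delta_zh+h(\cdot+z)\,\delta_z\zeta$, we have $|\omega\,\Xi[u]-\zeta\omega\,\Xi[h]|+|\D u-\zeta\D h|\le C\Gamma$, where
\begin{equation*}
\Gamma(x,t):=\beta\int_{\R^k}\frac{|h(x+z)|\,|\delta_z\zeta(x)|}{(|z|+|t|)^{n+\alpha}}\,dz.
\end{equation*}
Hence, by~\eqref{eq:graph1},
\begin{equation}\label{eq:garding}
|\omega\,\Xi[u]|\le\zeta|\tilde a_h^\perp|+C_0\eta\,\D u+C\Gamma.
\end{equation}
Now $|\delta_z\zeta(x)|\le C\zeta_0^n(x+z)\,|z|+C\min\set{|z|,1}^{n+1}$. By Young's convolution inequality,
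\begin{equation*}
\|\Gamma(\cdot,t)\|_{L^2}\le C\omega(t)\big(\|\zeta_0^nh\|_{L^2}+\|h\|_{L^1}\big)\quad\text{for }|t|<1.
\end{equation*}
For $|t|\ge1$ we simply use $\|\Xi[u](\cdot,t)\|_{L^2}\le C|t|^{-1}\|u\|_{L^2}\le C|t|^{-1}\|\zeta_0^nh\|_{L^2}$. Combining these bounds with~\eqref{eq:graph2}, \eqref{eq:perp} and~\eqref{eq:garding}, we get
\begin{equation*}
[u]_\alpha\le C\eps+C_0\eta\,[u]_\alpha+C\|\zeta_0^nh\|_{L^2}.
\end{equation*}
We fix $\eta$ so that $C_0\eta\le\frac14$ for all the constants $C_0$ above.

Since $u$ is supported in $D_5$, we have $\|u\|_{H^{1/2}}\le C[u]_\alpha$. By H\"older's and Sobolev's inequalities,
\begin{equation*}
\|\zeta_0^nh\|_{L^2}\le\|u\|_{L^{2n/(n-1)}}^{\frac n{n+1}}\|h\|_{L^1}^{\frac1{n+1}}\le C[u]_\alpha^{\frac n{n+1}}\,\eps^{\frac1{n+1}}.
\end{equation*}
As $[u]_\alpha<+\infty$, we conclude that $\|u\|_{L^2}+[u]_\alpha\le C\eps$.

\smallskip
\textit{Step~5: an integer filling of the error}. Let $\zeta_1$ be a cut-off between $\Cy_4$ and $\Cy_5$. The real cycle $Z:=\de(\zeta_1V)$ equals $T-G_u$ in $\Cy_4$. By~\eqref{eq:V} and \cref{res:leibniz}(i), $\M^\alpha(Z)\le C\eps^2$. So~\eqref{eq:mint} gives $\F_{\Cy_4}(T-G_u;\ell)\le C\eps^2\ell^\alpha$ for all~$\ell$, and \cref{res:fill} provides~$W$.

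Both $\de W-Z$ and $T-G_u-\de W$ vanish in $\Cy_3$. Their norms $\|\cdot\|_*$ are at most $C\eps^2$ and $C\eps$, respectively. The bound on $a_{\de W}$ and~\eqref{eq:split} then follow from~\eqref{eq:far}.
\end{proof}

A local change of $T$ affects $a_T$ on the whole space. The next estimate controls the resulting change of the excess far away.

\begin{corollary}[Tail estimate]\label{res:tail}
If $T$ satisfies $(H_\eps)$ and $|q(y)|\le M\beta(1+|y|)^{-n-\alpha}$, then
\begin{equation*}
\big(\Phi(a_T+q)-\Phi(a_T)\big)_+(\R^n)\le CM(\eps+M).
\end{equation*}
\end{corollary}

\begin{proof}
We first prove the bound in $B_1$, using only that $|q|\le M\beta$ there. If $\eps>\eps_0$, it is trivial. Otherwise let $\tilde\omega:=\omega(t-u(x))$, so that $\tilde\omega\ge c\beta$ in $B_1$. By \cref{res:lip}, \cref{res:graph} and the Cauchy--Schwarz inequality, $|a_T-\tilde\omega\tau_0|(B_1)\le C\eps$. The bound then follows from~\eqref{eq:Phi2} with $s=\tilde\omega$.

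Applying this to $T_R$, we see that $B_R\setminus B_{R/2}$ contributes at most $CMR^{-\alpha}(\eps R^\gamma+M)$ for $1\le R\le R_0$. These terms are summable over dyadic $R$ because $\gamma<\alpha_0$. The complement of $B_{R_0}$ contributes at most $CMR_0^{-\alpha}\le CM\eps$.
\end{proof}

\section{Excess decay and regularity}\label{sec:decay}

\subsection{The linearized problem}\label{subsec:blowup}

Throughout this subsection, $T_i$ satisfies $(H_{\eps_i})$ with exponent $\alpha_i$, where $\eps_i\to0^+$ and $\alpha_i\to\alpha\in[\alpha_0,1]$. We pass to subsequences without relabeling. We let $u_i$, $W_i$, $b_i$ be given by \cref{res:lip}, and write $a_i:=a_{T_i}$.

We have $u_i\to0$ uniformly. By Rellich's Theorem, $u_i/\eps_i\to v$ in $L^2$, with $v$ supported in $\overline{D_5}$ and $\|v\|_{L^2}+[v]_\alpha\le C$.

\begin{proposition}[Linearization]\label{res:linear}
The following hold.
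\begin{enumerate}[(i)]
\item $|(-\Delta)^{\frac{1+\alpha}2}v|\le C$ in $D_1$, in the sense of distributions.
\item If $\|T_i-P_0\|_*=o(\eps_i)$, then $\Phi(a_i)(B_1)=o(\eps_i^2)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The measures $\omega_i\,dy$ converge to the measure $\bar\omega:=|I_\beta P_0|$. If $\alpha=1$, then $\bar\omega=\Haus k\res P_0$, and we set $\Xi[w]:=\nabla w$. In all cases, $\|\Xi[w]\|_{L^2(\bar\omega)}=c_\alpha[w]_\alpha$.

By~\eqref{eq:split}, we may assume that $b_i^\perp/(\eps_i\omega_i)$ converges uniformly in $\Cy_{5/2}$ to a field $B$ with $|B|+\Lip(B)\le C$. We may also assume that, as measures in $\Cy_{5/2}$,
\begin{equation*}
\eps_i^{-2}\,\Phi(a_i)\weakto\nu,
\qquad
\eps_i^{-2}\,\omega_i^{-1}(\D u_i)^2\,dy\weakto\sigma.
\end{equation*}
Fix $\rho\in(\frac32,2)$ with $\sigma(\de\Cy_\rho)=0$, and set
\begin{equation*}
\mathcal Q(w):=\frac12\int_{\Cy_\rho}|\Xi[w]+B|^2\,d\bar\omega.
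\end{equation*}
We claim that, for every $\phi\in C^\infty_c(D_1;\R^d)$,
\begin{equation}\label{eq:claim}
\mathcal Q(v)\le\nu(\Cy_\rho)\le\mathcal Q(v+\phi)+C\|\phi\|_{L^1}\big(1+\|\phi\|_{L^1}\big).
\end{equation}

\smallskip
\textit{Step~1: the lower bound}. Let $h_i$ be equi-Lipschitz and supported in $D_5$, with $h_i/\eps_i\to w$ in $L^2$ and $[w]_\alpha<+\infty$. Then $h_i\to0$ uniformly, so all minors of $\nabla h_i$ tend to $0$ weakly* in $L^\infty$. By~\eqref{eq:ruled}, it follows that
\begin{equation}\label{eq:weaklim}
\eps_i^{-1}(a_{h_i}+b_i)^\perp\to(\Xi[w]+B)\,\bar\omega\quad\text{as distributions in }\Cy_{5/2}.
\end{equation}
In particular, by~\eqref{eq:split}, $a_i^\perp/\eps_i\to(\Xi[v]+B)\bar\omega$. Also, $|a_i|\weakto\bar\omega$ by \cref{res:H}(ii). By~\eqref{eq:Phi}, every test field $\psi$ supported in $\Cy_\rho$ satisfies
\begin{equation*}
\Phi(a_i)\ge\eps_i\,\psi\cdot a_i^\perp-\tfrac12\eps_i^2|\psi|^2|a_i|.
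\end{equation*}
We divide by $\eps_i^2$, pass to the limit and take the supremum over~$\psi$. This gives the first inequality in~\eqref{eq:claim}.

\smallskip
\textit{Step~2: the competitor}. Let $0<\lambda<\delta<\frac1{10}$, and let $\zeta$ be a cut-off between $D_{\rho-\delta}$ and~$D_\rho$. We set
\begin{equation*}
h_i:=u_i+\zeta\,(\varsigma_\lambda*u_i-u_i)+\eps_i\phi.
\end{equation*}
Then $\Lip(h_i)\le\frac12$ for large $i$, and $h_i/\eps_i\to w:=v+\zeta(\varsigma_\lambda*v-v)+\phi$ in $L^2$. Moreover,
\begin{equation}\label{eq:moll}
\|\varsigma_\lambda*u_i-u_i\|_{L^2}\le C\lambda^{1/2}\eps_i.
\end{equation}
We apply \cref{res:leibniz}(ii) to $W_i$. This gives a radius $\rho_i\in(\rho+\delta,\rho+2\delta)$ and an error term $g_i$ with $\|g_i\|_{L^1}=o(\eps_i^2)$. Consider the cycle
\begin{equation*}
Z_i:=G_{h_i}-G_{u_i}-\de(W_i\res\Cy_{\rho_i}).
\end{equation*}
Then $a_{T_i+Z_i}+g_i$ equals $a_{h_i}+b_i$ in $\Cy_{\rho_i}$, and it equals $a_i+q_i$ outside, where $q_i:=a_{h_i}-a_{u_i}$. By~\eqref{eq:kernel}, \eqref{eq:ruled} and~\eqref{eq:moll}, outside $\Cy_{\rho_i}$ we have
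\begin{equation*}
|q_i(y)|\le\eps_iM\beta_i(1+|y|)^{-n-\alpha_i},
\qquad
M:=C\|\phi\|_{L^1}+C_\delta\lambda^{1/2}.
\end{equation*}
By~\eqref{eq:minPhi} and \cref{res:tail}, we deduce that
\begin{equation}\label{eq:compare}
\nu(\Cy_\rho)\le\liminf_{i\to+\infty}\eps_i^{-2}\int_{\Cy_{\rho+2\delta}}\Phi(a_{h_i}+b_i)\,dy+CM(1+M).
\end{equation}

\smallskip
\textit{Step~3: the upper bound}. We split the integral in~\eqref{eq:compare} into two parts.

On $D_{\rho-\delta}$ we have $h_i=f_i:=\varsigma_\lambda*u_i+\eps_i\phi$, and $f_i/\eps_i$ is bounded in~$C^2$. We apply~\eqref{eq:graph1} to $f_i$, and~\eqref{eq:far} to $G_{h_i}-G_{f_i}$. In $\Cy_{\rho-2\delta}$ this gives
\begin{equation*}
a_{h_i}+b_i=\omega_i(t-f_i(x))\,(\tau_0+\eps_iX_i),
\end{equation*}
where $X_i$ is bounded and $X_i^\perp$ is equi-Lipschitz up to an error $O(\eps_i)$. So $X_i^\perp$ converges uniformly along a subsequence. By~\eqref{eq:weaklim}, its limit equals $\Xi[w]+B$ at $\bar\omega$-a.e.\ point. Since $\Phi(\tau_0+\eps X)=\frac12\eps^2|X^\perp|^2+O(\eps^3)$ for bounded $X$, we get
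\begin{equation*}
\limsup_{i\to+\infty}\eps_i^{-2}\int_{\Cy_{\rho-2\delta}}\Phi(a_{h_i}+b_i)\,dy\le\mathcal Q(w).
\end{equation*}

In the remaining shell we use~\eqref{eq:Phi} and~\eqref{eq:graph1}. After the change of variables $t\mapsto h_i(x)+t$, the integrand is at most $C(\D h_i)^2/\omega_i+C\eps_i^2\omega_i$. Moreover,
\begin{equation*}
\D h_i\le\D u_i+\varsigma_\lambda*\D u_i+C_\phi\eps_i\omega_i+\Gamma_i,
\end{equation*}
where the convolution acts in $x$, and $\Gamma_i$ is defined as $\Gamma$ in the proof of \cref{res:lip} with $\varsigma_\lambda*u_i-u_i$ in place of~$h$. By~\eqref{eq:moll}, $\|\Gamma_i(\cdot,t)\|_{L^2}\le C_\delta\lambda^{1/2}\eps_i\,\omega_i(t)$. Let $\mathcal S_\delta:=\overline{\Cy_{\rho+4\delta}}\setminus\Cy_{\rho-4\delta}$. We obtain
\begin{equation*}
\limsup_{i\to+\infty}\eps_i^{-2}\int_{\Cy_{\rho+2\delta}\setminus\Cy_{\rho-2\delta}}\Phi(a_{h_i}+b_i)\,dy\le C\sigma(\mathcal S_\delta)+C_\phi\,\bar\omega(\mathcal S_\delta)+C_\delta\lambda.
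\end{equation*}
We now let $\lambda\to0^+$, so that $[w-v-\phi]_\alpha\to0$, and then $\delta\to0^+$. This proves~\eqref{eq:claim}.

\smallskip
\textit{Step~4: conclusion}. We replace $\phi$ by $s\phi$ in~\eqref{eq:claim} and let $s\to0^\pm$. This gives
\begin{equation*}
\bigg|\int_{\Cy_\rho}(\Xi[v]+B)\cdot\Xi[\phi]\,d\bar\omega\bigg|\le C\|\phi\|_{L^1}.
\end{equation*}
The term containing $B$ is at most $C\|\phi\|_{L^1}$, by an integration by parts in~$x$. Outside $\Cy_\rho$ we have $|\omega\,\Xi[\phi]|\le C\beta|y|^{-n-\alpha}\|\phi\|_{L^1}$, so the $L^2(\bar\omega)$ norm of $\Xi[\phi]$ there is at most $C\|\phi\|_{L^1}$. Hence
\begin{equation*}
\bigg|\int_{\R^n}\Xi[v]\cdot\Xi[\phi]\,d\bar\omega\bigg|\le C\|\phi\|_{L^1},
\end{equation*}
which is (i) by~\eqref{eq:graph2}.

Under the assumption of (ii), $a_i^\perp/\eps_i\to0$ as distributions. So $\mathcal Q(v)=0$, and~\eqref{eq:claim} with $\phi=0$ gives $\nu(\Cy_\rho)=0$.
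\end{proof}

We shall need to change the reference plane. Given a ball $B_r(y)$, let $y_P$ be the point of $P$ nearest to~$y$, and set $\mathbf d(P,P'):=|\tau_P-\tau_{P'}|+|y_P-y_{P'}|/r$. If $P$ meets $B_{r/2}(y)$ and $P'$ meets $B_r(y)$, then $\mathbf d(P,P')$ is comparable to $r^{-k-1}\F_{B_r(y)}(P-P';r)$. Since $|p|-\tau_P\cdot p=\frac12|p|\,\big|\frac p{|p|}-\tau_P\big|^2$, we then have
\begin{equation}\label{eq:planes}
\begin{split}
\mathbf d(P,P')^2&\le C\big(\E(T,P,y,r)+\E(T,P',y,r)\big),\\
\E(T,P',y,r)&\le2\E(T,P,y,r)+C\big(1+\Theta_T(y,r)\big)\,\mathbf d(P,P')^2.
\end{split}
\end{equation}

\begin{corollary}[Excess decay]\label{res:decay}
Along a subsequence, there are planes $P_i'\to P_0$ such that $\E(T_i,P'_i,0,\frac34)=o(\eps_i^2)$.
\end{corollary}

\begin{proof}
For each $R\in\N$ we apply \cref{res:lip} and \cref{res:linear}(i) to $(T_i)_R$, which satisfies $(H_{\eps_iR^\gamma})$. Let $\bar v_R$ be the corresponding limit, along a diagonal subsequence.

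Fix $\gamma'\in(\gamma,\alpha_0)$. The operator $(-\Delta)^{(1+\alpha)/2}$ is elliptic of order $1+\alpha$. By interior $L^p$ estimates~\cite{T81}*{Chapter~XI} and Sobolev embedding, $\bar v_R$ is bounded in $C^{1,\gamma'}(D_{1/2})$, uniformly in~$R$.

Let $v_R(x):=R^{1+\gamma}\bar v_R(x/R)$. By \cref{res:lip} and~\eqref{eq:ruled}, $(T_i-P_0)/\eps_i$ converges in $\Cy_{3R}$ to $\de(v_R\wedge\tau_0\,\Haus k\res P_0)$. Hence the restrictions of the maps $v_R$ to $D_R$ agree, and they define one map $v_\infty$ on~$\R^k$. Since
\begin{equation*}
[\nabla v_\infty]_{C^{0,\gamma'}(D_{R/2})}\le C_{\alpha}R^{\gamma-\gamma'}\to0
\quad\text{as }R\to+\infty,
\end{equation*}
the map $v_\infty$ is affine. Let $P'_i$ be the graph of $\eps_iv_\infty$. By \cref{res:lip} and~\eqref{eq:ruled} again,
\begin{equation}\label{eq:flatsmall}
\F_{B_R}(T_i-P'_i;R)=o(\eps_i)\quad\text{for every fixed }R.
\end{equation}

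We move $T_i$ by a rigid motion, at distance $O(\eps_i)$ from the identity, which takes $P_i'$ to~$P_0$. By~\eqref{eq:planes} and \cref{res:H}(ii), the new currents $T_i'$ satisfy $(H_{C'\eps_i})$ with a larger constant~$A$, for some $C'$ independent of~$i$. By~\eqref{eq:flatsmall} and \cref{res:H}(i), $\|T'_i-P_0\|_*=o(\eps_i)$. We conclude by applying \cref{res:linear}(ii) to $T_i'$.
\end{proof}

\subsection{Proof of \texorpdfstring{\cref{res:main}}{Theorem 1.2}}

We divide the proof into three steps. Constants do not depend on $A$ unless this is indicated.

\smallskip
\textit{Step~1: iteration}. Let $T$ be an $\alpha$-minimizer in $B_1$ with $0\in\supp T$. We say that $(*_j)$ holds if $\Theta_T(0,2^{-j})\le2\theta_\alpha$ and there is a plane $P^j$ meeting $B_{2^{-j-1}}$ such that
\begin{equation*}
\E(T,P^j,0,2^{-j})\le2^{-2\gamma j}.
\end{equation*}
We claim that there is $J_0=J_0(n,\alpha_0,\gamma)$ such that, if $J\ge J_0$ and $(*_j)$ holds for $0\le j\le J$, then $(*_{J+1})$ holds.

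By~\eqref{eq:planes} and a geometric summation, in the ball $B_{2^{-j}}$ we have
\begin{equation}\label{eq:sum}
\mathbf d(P^j,P^J)\le C2^{-\gamma j}\quad\text{for }0\le j\le J.
\end{equation}
Hence $\E(T,P^J,0,r)\le Cr^{2\gamma}$ for $2^{-J}\le r\le1$. We dilate by $2^J$, and apply a rigid motion taking $P^J$ to $P_0$ and its point nearest to the origin to~$0$. The resulting current satisfies $(H_\eps)$ with $\eps=C2^{-\gamma J}$, and with a constant $A$ depending only on $n$, $\alpha_0$ and~$\gamma$. The old origin becomes a point $y=(0,t)$ of its support, with $|t|\le\frac12$.

Suppose that the claim fails along a sequence $J_i\to+\infty$. By \cref{res:H}(iii), the rescaled currents $T_i$ and the points $y_i$ satisfy $y_i\to0$ and $\Theta_{T_i}(y_i,\frac12)\le\frac32\theta_{\alpha_i}$. By \cref{res:decay}, $\E(T_i,P_i',y_i,\frac12)=o(2^{-2\gamma J_i})$ for planes $P'_i\to P_0$. So $(*_{J_i+1})$ holds for large~$i$, a contradiction.

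\smallskip
\textit{Step~2: initialization}. Let $T$ be as in the statement, so that $\Theta_T(0,1)\le A$. By~\eqref{eq:mint} and \cref{res:fill}, there is an integer rectifiable $S$ with $\M(S)\le CA\eps_*^\kappa$ such that $T':=T-\de S$ equals $P_0$ in $B_{7/8}$. By~\eqref{eq:far}, $|a_{T'}-a_{P_0}|\le CA$ in $B_{5/6}$. So, for $y\in B_{3/4}$ and small $R$, \cref{res:comparison} gives
\begin{equation*}
\Phi(a_T)(B_R(y))\le CA(R^n+R^{-\alpha}\eps_*^\kappa),
\qquad
|a_T|(B_R(y))\le\tfrac32\theta_\alpha R^{k+\beta}+CA(R^n+R^{-\alpha}\eps_*^\kappa).
\end{equation*}
Moreover, by \cref{res:clear}(ii), $\supp T\cap B_{3/4}$ lies in an arbitrarily thin neighborhood of $P_0$ if $\eps_*$ is small.

Fix $J_1\ge J_0$, to be chosen below. We take first $r_0>0$ small, and then $\eps_*$ small, depending on $A$ and~$J_1$. Then, for every $y\in\supp T\cap B_{3/4}$, the image of $T$ under $y'\mapsto(y'-y)/r_0$ satisfies $(*_j)$ for $0\le j\le J_1$, with $P^j$ equal to the image of~$P_0$. By Step~1, it satisfies $(*_j)$ for all~$j$.

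\smallskip
\textit{Step~3: conclusion}. By~\eqref{eq:sum}, the planes $P^j$ converge. Scaling back, for each $y\in\supp T\cap B_{3/4}$ we obtain a plane $P_y\ni y$ such that
\begin{equation*}
|\tau_{P_y}-\tau_0|\le C2^{-\gamma J_1},
\qquad
\F_{B_r(y)}(T-P_y;r)\le Cr^{k+1}(r/r_0)^\gamma\ \text{ for }r\le r_0.
\end{equation*}
We fix $J_1$ so that all these planes have slope at most $\frac1{10}$. Let $y,y'$ be two such points with $0<|y-y'|\le r_0/4$. Comparing $P_y$ and $P_{y'}$ in $B_{2|y-y'|}(y)$, we get
\begin{equation}\label{eq:holder}
|\tau_{P_y}-\tau_{P_{y'}}|+\frac{\dist(y',P_y)}{|y-y'|}\le C\Big(\frac{|y-y'|}{r_0}\Big)^\gamma.
\end{equation}
If $\eps_*$ is small, the support lies in a slab much thinner than $r_0$. So, by~\eqref{eq:holder}, each vertical fiber contains at most one point of $\supp T\cap\Cy_{1/2}$. By \cref{rem:proj}, it contains exactly one. Hence this set is the graph of a map $u$, and $\|u\|_{C^{1,\gamma}(D_{1/2})}\le C_A$ by~\eqref{eq:holder}.

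A flat chain without boundary supported in a connected oriented $C^1$ submanifold of the same dimension is a multiple of it~\cite{F69}*{4.1.31}. By \cref{rem:proj}, the multiplicity is~$1$. Thus $T=G_u$ in $\Cy_{1/2}$. \qed

\section{The Plateau problem and its asymptotics as \texorpdfstring{$\alpha\to1^-$}{alpha tends to 1-}}\label{sec:plateau}

\begin{proof}[Proof of \cref{res:plateau}]
We may assume that $\Omega=B_1$. We write $\mathcal E_\alpha(T)$ for the functional in~\eqref{eq:plateau}.

\smallskip
\textit{Step~1: coercivity}. Let $T$ be admissible and $Z:=T-T_0$. We apply \cref{res:real} with $\ell=1$ and take the cone over~$F_1$. This gives a real current $S$, supported in $\overline{B_2}$, with $Z=\de S$ and $\M(S)\le C\M^\alpha(Z)$. By~\eqref{eq:kernel},
\begin{equation}\label{eq:outer}
|a_Z|(\R^n\setminus B_R)\le C\beta R^{-\alpha}\,\M^\alpha(Z)\quad\text{for }R\ge4.
\end{equation}
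Choosing $R$ large, we get
\begin{equation}\label{eq:coercive}
\mathcal E_\alpha(T)\ge\M^\alpha(Z)-2|a_Z|(\R^n\setminus B_R)-2|a_{T_0}|(B_R)\ge\tfrac12\M^\alpha(Z)-C\M(T_0).
\end{equation}

\smallskip
\textit{Step~2: proof of (i)}. By~\eqref{eq:coercive} and \cref{res:FF}(ii), a minimizing sequence has a subsequence converging to an admissible chain. The functional $T\mapsto|a_T|(B_R)$ is lower semicontinuous. By~\eqref{eq:outer}, the contribution of $\R^n\setminus B_R$ to $\mathcal E_\alpha$ is uniformly small for large~$R$. Hence the limit solves~\eqref{eq:plateau}. Any solution is clearly an $\alpha$-minimizer in $\Omega\setminus\supp\de T_0$, and the bound on its support is~\eqref{eq:haus}.

\smallskip
\textit{Step~3: proof of (ii)}. Since $\mathcal E_{\alpha_i}(T_i)\le0$, the numbers $\M^{\alpha_i}(T_i-T_0)$ are bounded by~\eqref{eq:coercive}. By \cref{res:FF}(ii), a subsequence of $T_i$ converges to an integral current $T$ with $\de T=\de T_0$.

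Let $T'$ be an integral current supported in $\overline\Omega$ with the same boundary, and let $R\ge4$. By minimality, \eqref{eq:outer} and~\eqref{eq:pointwise},
\begin{equation*}
\M(T)\le\liminf_{i\to+\infty}|a_{T_i}|(B_R)\le\limsup_{i\to+\infty}|a_{T_i}|(B_R)\le\M(T').
\end{equation*}
The projection onto $\overline\Omega$ does not increase mass, so $T$ is mass-minimizing in~$\R^n$. Taking $T'=T$, we also get $|a_{T_i}|\weakto|T|$.

Let $y\in\supp T\cap(\Omega\setminus\Sigma)$. There is $A$ such that $|T|(\overline{B_R(y)})\le\frac A2R^k$ for all $R>0$. Moreover, $|a_{T_i}|(B_R(y))\le C_{T_0}R^{\beta_i}$ for $R\ge1$. Hence, for each fixed $r>0$ and all large~$i$,
\begin{equation*}
|a_{T_i}|(B_R(y))\le AR^{k+\beta_i}\quad\text{for all }R\ge r.
\end{equation*}
Choose $\gamma<\gamma'<\alpha_0<1$. Since $T$ is smooth and of multiplicity one near~$y$, we can fix $r$ so small that $r^{-k-1}\F_{B_r(y)}(T-P;r)<\eps_*$. Here $P$ is the tangent plane to $T$ at~$y$, and $\eps_*$ corresponds to $\alpha_0$, $\gamma'$ and~$A$. The same inequality holds for $T_i$ when $i$ is large.

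By \cref{res:main}, in a fixed neighborhood of $y$ the currents $T_i$ are graphs which are bounded in $C^{1,\gamma'}$. So they converge to $T$ in $C^{1,\gamma}$. Near a point of $\Omega\setminus\supp T$ they vanish for large $i$, by \cref{res:clear}(ii). A finite covering of $\overline O$ completes the proof.
\end{proof}

\begin{bibdiv}
\begin{biblist}

\bib{A68}{article}{author={Almgren, F. J.}, title={Existence and regularity almost everywhere of solutions to elliptic variational problems among surfaces of varying topological type and singularity structure}, journal={Ann. of Math. (2)}, volume={87}, date={1968}, pages={321--391}}

\bib{A00}{book}{author={Almgren, F. J.}, title={Almgren's big regularity paper}, publisher={World Scientific}, date={2000}}

\bib{ADPM11}{article}{author={Ambrosio, L.}, author={De Philippis, G.}, author={Martinazzi, L.}, title={Gamma-convergence of nonlocal perimeter functionals}, journal={Manuscripta Math.}, volume={134}, date={2011}, pages={377--403}}

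\bib{B82}{article}{author={Bombieri, E.}, title={Regularity theory for almost minimal currents}, journal={Arch. Rational Mech. Anal.}, volume={78}, date={1982}, pages={99--130}}

\bib{CRS10}{article}{author={Caffarelli, L.}, author={Roquejoffre, J.-M.}, author={Savin, O.}, title={Nonlocal minimal surfaces}, journal={Comm. Pure Appl. Math.}, volume={63}, date={2010}, pages={1111--1144}}

\bib{CV13}{article}{author={Caffarelli, L.}, author={Valdinoci, E.}, title={Regularity properties of nonlocal minimal surfaces via limiting arguments}, journal={Adv. Math.}, volume={248}, date={2013}, pages={843--871}}

\bib{CFP24}{article}{author={Caselli, M.}, author={Freguglia, M.}, author={Picenni, N.}, title={A nonlocal approximation of the area in codimension two}, date={2024}, note={arXiv:2406.13696}}

\bib{CFP26}{article}{author={Caselli, M.}, author={Freguglia, M.}, author={Picenni, N.}, title={Another look at a notion of fractional mass in codimension two}, date={2026}, note={arXiv:2607.00810}}

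\bib{CHKOP}{article}{author={Cicalese, M.}, author={Heilmann, T.}, author={Kubin, A.}, author={Onoue, F.}, author={Ponsiglione, M.}, title={A notion of $s$-fractional mass for $1$-currents in higher codimension}, date={2024}, note={Preprint}}

\bib{CS19}{article}{author={Comi, G. E.}, author={Stefani, G.}, title={A distributional approach to fractional Sobolev spaces and fractional variation: existence of blow-up}, journal={J. Funct. Anal.}, volume={277}, date={2019}, pages={3373--3435}}

\bib{CS23}{article}{author={Comi, G. E.}, author={Stefani, G.}, title={A distributional approach to fractional Sobolev spaces and fractional variation: asymptotics I}, journal={Rev. Mat. Complut.}, volume={36}, date={2023}, pages={491--569}, note={arXiv:1910.13419}}

\bib{CS24}{article}{author={Comi, G. E.}, author={Stefani, G.}, title={On sets with finite distributional fractional perimeter}, date={2023}, note={arXiv:2303.10989}}

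\bib{DG61}{book}{author={De Giorgi, E.}, title={Frontiere orientate di misura minima}, publisher={Editrice Tecnico Scientifica, Pisa}, date={1961}}

\bib{DDHM}{article}{author={De Lellis, C.}, author={De Philippis, G.}, author={Hirsch, J.}, author={Massaccesi, A.}, title={On the boundary behavior of mass-minimizing integral currents}, journal={Mem. Amer. Math. Soc.}, volume={291}, date={2023}, number={1446}}

\bib{F69}{book}{author={Federer, H.}, title={Geometric measure theory}, publisher={Springer, New York}, date={1969}}

\bib{FF60}{article}{author={Federer, H.}, author={Fleming, W. H.}, title={Normal and integral currents}, journal={Ann. of Math. (2)}, volume={72}, date={1960}, pages={458--520}}

\bib{MS23}{article}{author={Mihaila, C.}, author={Seguin, B.}, title={A definition of fractional $k$-dimensional measure: bridging the gap between fractional length and fractional area}, date={2023}, note={arXiv:2303.11542}}

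\bib{SS82}{article}{author={Schoen, R.}, author={Simon, L.}, title={A new proof of the regularity theorem for rectifiable currents which minimize parametric elliptic functionals}, journal={Indiana Univ. Math. J.}, volume={31}, date={1982}, pages={415--434}}

\bib{S15}{article}{author={Serra, J.}, title={Regularity for fully nonlinear nonlocal parabolic equations with rough kernels}, journal={Calc. Var. Partial Differential Equations}, volume={54}, date={2015}, pages={615--629}}

\bib{T81}{book}{author={Taylor, M. E.}, title={Pseudodifferential operators}, publisher={Princeton University Press}, date={1981}}

\bib{WW26}{article}{author={Wang, K.}, author={Wang, Y.}, title={Improvement of flatness for stationary nonlocal minimal surfaces}, date={2026}, note={arXiv:2612.16649}}

\bib{W99}{article}{author={White, B.}, title={The deformation theorem for flat chains}, journal={Acta Math.}, volume={183}, date={1999}, pages={255--271}}

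\bib{Y18}{article}{author={Young, R.}, title={Quantitative nonorientability of embedded cycles}, journal={Duke Math. J.}, volume={167}, date={2018}, pages={41--108}}

\bib{Z19}{article}{author={Z\"ust, R.}, title={Functions of bounded fractional variation and fractal currents}, date={2018}, note={arXiv:1802.07125}}

\end{biblist}
\end{bibdiv}

\end{document}
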